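\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[DIV12]{typearea}

\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pP}{\mathbb{P}}
\newcommand{\pE}{\mathbb{E}}
\newcommand{\Prw}{\operatorname{P}}
\newcommand{\Erw}{\operatorname{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cone}{\mathbf{A1}}
\newcommand{\ciso}{\mathbf{I}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newenvironment{proof1}{\noindent{\bf Proof:}}{\hspace*{\fill}$\Box$\par\vskip2ex}
\newenvironment{proof2}[1]{\noindent{\bf Proof of #1:}}{\hspace*{\fill}$\Box$\par\vskip2ex}

\begin{document}

\title{Annealed local estimates and a Harnack inequality for non-ballistic
  random walks in random environment at arbitrary disorder}
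\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We study nearest neighbor random walks on $\Z^d$ in an i.i.d.\ random
  environment whose law is invariant under the coordinate reflections. The
  disorder may be arbitrarily strong, and no coordinate has to be balanced.
  We show that the annealed law of the walk at a geometric time fills the
  box $Q$ in which the walk typically stays: every point of $Q$ has
  probability at least $1/|Q|$, up to a power of $\log|Q|$, and no sparse
  set carries noticeable mass. The lower bound comes from a weak Harnack
  inequality for averages of quenched harmonic functions. For isotropic
  elliptic environments we also obtain, up to logarithms, a pointwise lower
  bound of the optimal order $L^{1-d}$ for the annealed exit law from a
  cube, and box crossing estimates in every dimension. None of the constants
  depends on the law of the environment. The proofs combine a substitute for
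  the Markov property of the annealed walk with Pl\"unnecke's inequality for
  sumsets.
\end{abstract}

{\let\thefootnote\relax
\footnotetext{MSC 2020 {\it subject classifications.} Primary 60K37;
  secondary 82C41, 11B13.}}

\section{Introduction and main results}
\subsection{The model}
Fix $d\geq 1$, and let $\mathcal{P}$ be the simplex of probability vectors
indexed by the $2d$ unit vectors $\pm e_1,\dots,\pm e_d$. An environment is
a family $\omega=(\omega_x)_{x\in\Z^d}$ of elements of $\mathcal{P}$. Under
$\pP$, the $\omega_x$ are independent with a common law $\mu$. The {\it
  random walk in random environment} (RWRE) $(X_n)_{n\geq 0}$ jumps from $x$
to $x+e$ with probability $\omega_x(e)$. Its quenched law when started at
$x$ is $\Prw_{x,\omega}$, and its annealed law is
$$\Prw_x=\pE\left[\Prw_{x,\omega}(\cdot)\right].$$
Under $\Prw_x$ the walk is in general not a Markov chain. We use two
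symmetry conditions.
\begin{itemize}
\item Condition $\cone$: for each $i$, the law $\mu$ is unchanged when the
  entries $p(e_i)$ and $p(-e_i)$ of $p\in\mathcal{P}$ are exchanged.
\item Condition $\ciso$: the law $\mu$ is invariant under all signed
  permutations of the coordinates, and $\omega_0(e)>0$ almost surely for
  every $e$.
\end{itemize}
The first is the reflection condition of~\cite{BB,BA}. The second is the
isotropy condition of~\cite{BK,BZ} together with ellipticity, and it implies
$\cone$. We never assume that $\omega$ is close to simple random walk or
uniformly elliptic.

For $t\in(1,\infty]$, let $N$ be a time independent of everything else with
$\Prw(N\geq n)=(1-1/t)^n$; thus $N=\infty$ if $t=\infty$. For finite $t$, we
are interested in the annealed heat kernel
$$q_t(x)=\Prw_0(X_N=x).$$
Let $\tau_V$ be the first time at which the walk is outside $V\subset\Z^d$,
and put
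$$\cR_V=\{X_n:\ n\leq N,\ n<\tau_V\}.$$

At strong disorder it is not known how far the walk travels in time $t$, so
we let the walk choose its own scale. A {\it box} is a set
$Q=\Z^d\cap\prod_{i=1}^d[-L_i,L_i]$ with integer half-sides $L_i\geq 0$.
Given $t$, we call $Q$
\begin{itemize}
\item {\it crossed}, if $\Prw_0(\cR_Q\text{ contains a point with
  }|x_i|=L_i)\geq 1/(4d)$ for each $i$;
\item {\it admissible}, if there are crossed boxes $\{0\}=Q^0\subset
  Q^1\subset\dots\subset Q^n=Q$ whose half-sides grow by at most one from
  each box to the next;
\item {\it natural}, if it is admissible and $\Prw_0(\tau_Q\leq N)\leq 1/4$.
\end{itemize}
So the walk is likely to stay in a natural box up to time $N$, but has a
fair chance of reaching each pair of its faces. A natural box exists for
every $\mu$ and every finite $t$. Under $\ciso$ and for $t=\infty$, all
cubes $\Lambda_L=\Z^d\cap[-L,L]^d$ are admissible. See
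Lemma~\ref{lem-boxes}. Throughout,
$$\lambda=\lambda(Q)=2+\log|Q|,$$
and $C$ denotes constants which depend on the dimension only, unless we say
otherwise.

\subsection{Our main results}
The first theorem is a local limit statement which is accurate up to powers
of a logarithm.

\begin{theorem}[Annealed local estimates]
\label{thm-local}
Assume $\cone$. Let $t<\infty$, and let $Q$ be a natural box.
\begin{enumerate}
\item[(i)] For every $x\in Q$,
$$q_t(x)\geq \frac{1}{\lambda^{C}\,|Q|}.$$
\item[(ii)] For every finite $A\subset\Z^d$,
$$\Prw_0(X_N\in A)\leq C\lambda^3\left(\frac{|A|}{|Q|}\right)^{1/d}.$$
\item[(iii)] With $\Prw_0$-probability at least $1-1/\lambda$,
$$\lambda^{-C}\leq |Q|\,q_t(X_N)\leq\lambda^{C}.$$
\end{enumerate}
\end{theorem}

The upper bound cannot be made pointwise: for simple random walk in $d\geq
3$, $q_t(0)$ has order $1/t$, while $|Q|$ has order $t^{d/2}$.

Behind part (i) is a Harnack inequality. We call $u$ {\it annealed harmonic}
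in $U\subset\Z^d$ if, for some deterministic $\varphi:\Z^d\to[0,1]$,
\begin{equation}
\label{eq-harmonic}
u(x)=\Erw_x\left[\varphi(X_\zeta);\,\zeta<\infty\right],\qquad
\zeta=N\wedge\tau_U .
\end{equation}
Annealed exit probabilities, annealed hitting probabilities and $x\mapsto
q_t(-x)$ are of this form. Such a function is an average of solutions to
different equations, and it has no mean value property of its own that we
could use.

\begin{theorem}[Weak Harnack inequality]
\label{thm-harnack}
Assume $\cone$. There is an integer $C_\ast=C_\ast(d)\geq 2$ with the
following property. Let $t\in(1,\infty]$, let $Q$ be admissible, and let $u$
be annealed harmonic in a set containing the dilated box $C_\ast Q$. If
$u\geq s$ on a subset of $Q$ with at least $\rho|Q|$ points, where
$0<\rho\leq 1$, then
$$\min_Q u\geq\left(\frac{\rho}{\lambda}\right)^{C}s.$$
\end{theorem}

In the isotropic case, this gives estimates in which no unknown scale
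appears.

\begin{theorem}[Exit laws and box crossings]
\label{thm-exit}
Assume $\ciso$.
\begin{enumerate}
\item[(i)] For $0<\alpha<1$ there is $C=C(d,\alpha)$ such that for $L\geq
  C$, for $|x|_\infty\leq(1-\alpha)L$ and for every lattice point
  $z=(L+1,z_2,\dots,z_d)$ with $|z_2|,\dots,|z_d|\leq(1-\alpha)L$,
$$\Prw_x\big(X_{\tau_{\Lambda_L}}=z\big)\geq\frac{1}{L^{d-1}(\log L)^{C}}.$$
\item[(ii)] For $L\geq C$ and every integer $k\geq 1$, the walk started at
  the origin leaves $[-L,kL]\times[-L,L]^{d-1}$ through the face
  $\{x_1=kL+1\}$ with annealed probability at least $(\log L)^{-Ck}$.
\end{enumerate}
\end{theorem}

The power of $L$ in (i) is optimal for every $\mu$, because the average of
the left side over $x\in\Lambda_L$ is at most $(2L+1)^{1-d}$;
see~\eqref{eq-totalmass}. Part (ii) is an estimate of Russo--Seymour--Welsh
type which needs no planarity.

Finally, the upper bound in Theorem~\ref{thm-local} has a version without
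any hypothesis.

\begin{theorem}[Arbitrary i.i.d.\ environments]
\label{thm-general}
Let $\mu$ be arbitrary and $2\leq t<\infty$. Let $Y_1,\dots,Y_d$ be
independent with law $q_t$. Then for every finite $A\subset\Z^d$,
$$
\Prw_0(X_N\in A)\cdot\Erw\left[|\det(Y_1,\dots,Y_d)|^{1/d}\right]\leq
C(\log t)^3\,|A|^{1/d}.
$$
\end{theorem}

Let us compare these statements with earlier work. Most of what is known
about non-ballistic RWRE in higher dimensions is perturbative. For small
isotropic disorder and $d\geq 3$, Bricmont and Kupiainen~\cite{BK} proved a
quenched invariance principle, and Sznitman and Zeitouni~\cite{SZZ} treated
diffusions. Bolthausen and Zeitouni~\cite{BZ} compared exit laws with those
of simple random walk. Baur and Bolthausen~\cite{BB} extended this to small
disorder under $\cone$, with quenched local estimates on boundary pieces of
diameter $L/(\log L)^{C}$. Baur~\cite{BA} then obtained an invariance
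principle when one coordinate is balanced in addition. He names two further
goals, a local limit theorem and the removal of the balanced coordinate, and
points to the control of large sojourn times as the obstacle to the second.
Our method needs no information on sojourn times. Traps affect the size of
the natural box, and Theorem~\ref{thm-local} holds whatever that size is.

At large disorder, results have relied on extra structure: balanced
environments~\cite{LAW,GZ,BD}, several coordinates which perform an ordinary
random walk~\cite{BSZ}, or the time reversal property of Dirichlet
environments~\cite{SAB}. Annealed local limit theorems are known for
ballistic walks, see Berger, Cohen and Rosenthal~\cite[Proposition
A.1]{BCR}, and for Sinai's walk, see Devulder~\cite{DEV}. The recent
preprints~\cite{OAI1,OAI2} prove the directional zero-one law and the
ballisticity of directionally transient walks. Ram\'irez, Rolla, Sabot and
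Weng~\cite{RRSW} draw consequences for large deviations; their non-ballistic
results assume a central limit theorem or small disorder. We know of no
earlier pointwise estimate with the correct power for general symmetric
environments in $d\geq 2$.

We should be clear about what is not achieved. The main open problem is the
invariance principle at arbitrary disorder, and we do not prove it. In
particular, we do not show that the sides of a natural box have order
$\sqrt t$. This does follow whenever a nondegenerate invariance principle is
available, as in~\cite{BA}, and Theorem~\ref{thm-local} then gives
$q_t(x)\geq t^{-d/2}(\log t)^{-C}$ for large $t$ and $|x|$ up to a multiple
of $\sqrt t$. Our estimates are for a geometric time rather than a fixed
one, and we do not know whether the logarithms can be removed. They are also
annealed. A proof which works for $d=1$, as ours does, cannot give quenched
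analogs, in view of the localization of Sinai's walk~\cite{GOL}.

\subsubsection{Plan of the paper and main ideas}
Section~\ref{Sglue} proves the basic tool, Proposition~\ref{prop-glue}. If
an annealed harmonic function is at least $s$ on a set which the annealed
walk from $x$ hits with probability $p$, then it is at least $ps$ at $x$, up
to a logarithm. For a Markov chain this is obvious. Here the path that leads
to the set has revealed a part of the environment, so a new path cannot
simply be attached at its end. Instead, we cut the old path where it first
touches the new one.

Section~\ref{Ssums} shows that adding the range of the walk to a sparse set
makes the set much larger. With Proposition~\ref{prop-glue}, this forces the
level sets of annealed harmonic functions to expand. In
Section~\ref{Santi} we play this against conservation of mass to obtain the
upper bounds. In Section~\ref{Sharnack}, an induction over scales shows that
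the walk cannot stay inside a sparse set. It uses many attempts on each
scale, so that the logarithmic losses do not accumulate.
Theorem~\ref{thm-harnack} follows, and Section~\ref{Slocal} deduces
Theorems~\ref{thm-local} and~\ref{thm-exit}.

Several ingredients are borrowed. The fact that annealed weights of disjoint
paths multiply is at the heart of the work of Zerner and Merkl~\cite{ZM} and
Berger~\cite{BER} on directional behavior. The form of
Proposition~\ref{prop-glue} is that of an inequality conjectured by Kozma
and Nitzan~\cite{KN} for percolation. The logarithm in it comes from Doob's
maximal inequality for conditional probabilities; we claim no priority for
this device, and related arguments may occur in~\cite{OAI1,OAI2}. The shape
of Theorem~\ref{thm-harnack}, and the idea of proving it through the growth
of level sets, go back to Krylov and Safonov~\cite{KS}. Apart from textbook
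facts, the only result we use without proof is Pl\"unnecke's inequality,
stated in~\eqref{eq-pluennecke}.

\subsection{Some notation}
We write $|A|$ for the cardinality of $A$. For $A,B\subset\Z^d$, the sets
$A+B$ and $A-B$ consist of all sums and all differences, and $A^{(k)}$ is
the $k$-fold sum $A+\dots+A$. For a box $Q$ and an integer $m\geq 1$, the
box $mQ$ has half-sides $mL_i$. Note that $mQ=Q^{(m)}$ and $|mQ|\leq
m^d|Q|$. Connectedness refers to the nearest neighbor graph.

The measures $\Prw_x$ and $\Prw_{x,\omega}$ also govern $N$. We set
$\inf\emptyset=\infty$. The positive constants $c$ and $C$ may change from
line to line, while numbered constants stay fixed. They never depend on
$\mu$, $t$ or $Q$. As $\lambda\geq 2$, a constant factor can always be
absorbed into a power of $\lambda$.

\section{A gluing inequality}
\label{Sglue}
In this section we only assume that the $\omega_x$ are independent. Their
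laws may differ from site to site. We fix $t$, $U$ and $\varphi$, and define
$u$ and $\zeta$ by~\eqref{eq-harmonic}. Thus $u=\pE[h]$ with
$$h(x)=\Erw_{x,\omega}\left[\varphi(X_\zeta);\,\zeta<\infty\right].$$

\subsection{Two consequences of independence}
The quenched probability that the walk begins with a given path
$(x_0,\dots,x_k)$ and that $N\geq k$ equals
\begin{equation}
\label{eq-weight}
(1-1/t)^k\prod_{j<k}\omega_{x_j}(x_{j+1}-x_j).
\end{equation}
This is a product of functions of single sites, and it involves only
$x_0,\dots,x_{k-1}$. We use this in two ways.

\begin{remark}
\label{rem-posterior}
Condition the annealed walk on such an initial path and on $N\geq k$. Then
the sites are still independent, and those outside $\{x_0,\dots,x_{k-1}\}$
keep their original law. The remainder of the walk is the annealed walk from
$x_k$ for this new product measure, and $N-k$ has the law of $N$.
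\end{remark}

For the second use, take a walk $X$ from $x$ and a walk $X'$ from $y$, with
independent times $N$, $N'$, and stop them at $\zeta$ and $\zeta'$. Put
$$
\Phi=\varphi(X'_{\zeta'})1_{\{\zeta'<\infty\}},\qquad
\kappa=\inf\left\{k\leq\zeta:\ X_k\in\{X'_n:n\leq\zeta'\}\right\}.
$$
Let $\cF_k$ be generated by $\zeta\wedge k$ and $(X_{j\wedge\zeta})_{j\leq
  k}$.

\begin{lemma}
\label{lem-contact}
Let $(Z_k)$ be nonnegative and adapted to $(\cF_k)$. The expectation of
$\Phi Z_\kappa 1_{\{\kappa<\infty\}}$ is the same under
$\Prw_x\otimes\Prw_y$, where the walks use independent environments, and
under $\pE[\Prw_{x,\omega}\otimes\Prw_{y,\omega}]$, where they share one.
\end{lemma}
\begin{proof1}
  Sum over the possible values $(x_0,\dots,x_k)$ of $(X_0,\dots,X_\kappa)$
  and over the possible finite paths $\gamma$ of $X'$ up to time $\zeta'$.
  These determine $\Phi Z_\kappa$. By the definition of $\kappa$, none of
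  $x_0,\dots,x_{k-1}$ lies on $\gamma$. Hence~\eqref{eq-weight} and the
  quenched probability of $\gamma$ are independent under $\pP$.
\end{proof1}

\subsection{The inequality}
\begin{proposition}
\label{prop-glue}
Let $A\subset\Z^d$ be finite and suppose that $u\geq s$ on $A$. Let
$T=\inf\{k\leq\zeta:X_k\in A\}$ and $p=\Prw_x(T<\infty)>0$. Then, with an
absolute constant $c>0$,
$$u(x)\geq\frac{c\,p\,s}{\log^3(2|A|/p)}.$$
\end{proposition}
\begin{proof1}
  We may assume $s>0$. Put $\Xi=\log(2|A|/p)\geq\log 2$.

  {\it Step 1: Predicting the hitting point.} For $y\in A$ define
$$
M_k(y)=\Prw_x\left(T<\infty,\,X_T=y\mid\cF_k\right),\qquad
S_k=\sum_{y\in A}\max_{j\leq k}M_j(y).
$$
Since $\sum_yM_k(y)\leq 1$, the increasing process $S$ starts at most at $1$
and has jumps at most $1$. By Doob's inequality, the supremum of a
$[0,1]$-valued martingale started at $m$ has mean at most
$\int_0^1(1\wedge m/r)\,dr=m+m\log(1/m)$. If $\sum_{y\in A}m_y\leq 1$, then
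concavity gives $\sum_ym_y\log(1/m_y)\leq 1+\log|A|$. Hence for every
stopping time $\nu$, on $\{\nu<\infty\}$,
$$\Erw_x\left[S_\infty-S_\nu\mid\cF_\nu\right]\leq a,\qquad a=2+\log|A|.$$
By Markov's inequality, after time $\nu$ the process $S$ increases by more
than $2a$ with conditional probability at most $1/2$. Applying this at time
$0$ and at the passage times of the levels $j(2a+1)$, we get
$$\Prw_x\left(S_\infty>j(2a+1)\right)\leq 2^{-j},\qquad j\geq 1.$$
So there is $K\leq C\Xi^2$ such that $\sigma=\inf\{k:S_k>K\}$ satisfies
$\Prw_x(\sigma<\infty)\leq p/2$. With $w(y)=\sup_{k<\sigma}M_k(y)$, we have
\begin{equation}
\label{eq-w}
\sum_{y\in A}w(y)\leq K,\qquad
\sum_{y\in A}\Prw_x\left(T<\infty,\,X_T=y,\,\sigma=\infty\right)\geq p/2.
\end{equation}

{\it Step 2: The first contact.} Fix $y\in A$ and work under
$\Prw_x\otimes\Prw_y$. If $T<\infty$ and $X_T=y$, then $\kappa\leq T$,
because $X'$ starts at $y$. Given $X'$ and $\zeta'$, the time $\kappa$ is a
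stopping time for $(\cF_k)$. Therefore
\begin{align*}
u(y)\Prw_x\left(T<\infty,\,X_T=y,\,\sigma=\infty\right)
&\leq\Erw_x\otimes\Erw_y\left[\Phi;\,T<\infty,\,X_T=y,\,\kappa<\sigma\right]\\
&=\Erw_x\otimes\Erw_y\left[\Phi\,M_\kappa(y);\,\kappa<\sigma\right].
\end{align*}
By Lemma~\ref{lem-contact}, the last expectation may be computed with both
walks in one environment. There we bound $M_\kappa(y)$ by $w(y)$, and
condition on $\omega$, $X$ and $\zeta$. Let $h^\ast=\sup_{k\leq\zeta}h(X_k)$.
The conditional mean of $\Phi1_{\{\kappa<\infty\}}$ is at most $h(y)$. It is
also at most $h^\ast$, by the strong Markov property of $X'$ at its first
visit to $\{X_k:k\leq\zeta\}$. Thus
$$
u(y)\Prw_x\left(T<\infty,\,X_T=y,\,\sigma=\infty\right)\leq
\pE\,\Erw_{x,\omega}\left[w(y)\,\big(h(y)\wedge h^\ast\big)\right].
$$
Divide by $u(y)\geq s$ and sum over $y$. With $\eta=\sum_{y\in
  A}h(y)/u(y)$, we obtain from~\eqref{eq-w}
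\begin{equation}
\label{eq-step2}
p/2\leq K\,\pE\,\Erw_{x,\omega}\left[\eta\wedge(h^\ast/s)\right].
\end{equation}

{\it Step 3: The quenched maximum.} Let $b=h(x)/s$. The strong Markov
property gives $\Prw_{x,\omega}(h^\ast/s>r)\leq 1\wedge(b/r)\leq 2b/(b+r)$.
Since $\eta$ depends on $\omega$ only, integration over $0<r<\eta$ yields
$$\Erw_{x,\omega}\left[\eta\wedge(h^\ast/s)\right]\leq 2b\log(1+\eta/b),$$
where the right side is $0$ if $b=0$. This function of $(b,\eta)$ is jointly
concave. We have $\pE[\eta]=|A|$ and $\pE[b]=\bar b$, where $\bar b=u(x)/s$.
Jensen's inequality and~\eqref{eq-step2} give
$$p\leq C\,\Xi^2\,\bar b\,\log\left(1+|A|/\bar b\right).$$
The right side increases with $\bar b$. At $\bar b=\e p/\Xi^3$, with $\e<1$,
it is at most $C\e(1+\log(1/\e))\,p$. This is less than $p$ if $\e$ is a
small absolute constant. Hence $\bar b\geq\e p/\Xi^3$.
\end{proof1}

From now on the environment is i.i.d.\ again. In particular, the law of
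$\cR_{y+V}$ under $\Prw_y$ is that of $y+\cR_V$ under $\Prw_0$.

\section{Boxes and sums of trajectories}
\label{Ssums}
\subsection{Existence of natural boxes}
\begin{lemma}
\label{lem-boxes}
For every $\mu$ and every $t<\infty$ there is a natural box. Under $\ciso$
and for $t=\infty$, every cube $\Lambda_L$ is admissible.
\end{lemma}
\begin{proof1}
  Start with $Q=\{0\}$, which is crossed. As long as there is an $i$ with
$$\Prw_0\left(\tau_Q\leq N,\ |X_{\tau_Q}\cdot e_i|=L_i+1\right)\geq 1/(4d),$$
increase this $L_i$ by one. The new box is crossed in direction $i$ by the
last display. It is crossed in the other directions because $\cR_Q$ grows
with $Q$. A crossed box satisfies $\Prw(N\geq L_i)\geq 1/(4d)$ for all $i$,
so the procedure ends. At that point $\Prw_0(\tau_Q\leq N)<1/4$.

Under $\ciso$, the walk leaves every finite set almost surely. By symmetry,
the first point it visits with $|x|_\infty=L$ has $|x_i|=L$ with probability
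at least $1/d$. So for $t=\infty$ all cubes are crossed.
\end{proof1}

\subsection{Sums of connected sets}
Pl\"unnecke's inequality, see~\cite[Theorem 3.1]{PET}, says the following.
If $A$ and $\Gamma$ are finite nonempty subsets of an abelian group and
$k\geq 1$, then there is a nonempty $A'\subset A$ with
$|A'+\Gamma^{(k)}|\leq(|A+\Gamma|/|A|)^k|A'|$. We use it with $k=d$, in the
form
\begin{equation}
\label{eq-pluennecke}
|A+\Gamma|\geq|A|^{1-1/d}\,\big|\Gamma^{(d)}\big|^{1/d}.
\end{equation}
For connected $\Gamma$, the sum $\Gamma^{(d)}$ is large for a topological
reason.

\begin{lemma}
\label{lem-cover}
Let $\Gamma\subset\Z^d$ be finite and connected with $0\in\Gamma$, and let
$v_1,\dots,v_d\in\Gamma$ be linearly independent. Every $x\in\Z^d$ can be
written as
\begin{equation}
\label{eq-cover}
x=\sum_{i=1}^dm_iv_i+\sum_{i=1}^dg_i+r,\qquad m_i\in\Z,\quad
g_i\in\Gamma,\quad r\in\Z^d,\quad|r|_1\leq d.
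\end{equation}
In particular, $|\Gamma^{(d)}|\geq c\,|\det(v_1,\dots,v_d)|$.
\end{lemma}
\begin{proof1}
  Let $\gamma_i:[0,1]\to\mathbb{R}^d$ be a continuous curve from $0$ to
  $v_i$ along edges of $\Gamma$. Extend it to $\mathbb{R}$ by
  $\gamma_i(s+1)=\gamma_i(s)+v_i$. Then
$$\gamma_1(s_1)+\dots+\gamma_d(s_d)=Bs+\beta(s),\qquad s\in\mathbb{R}^d,$$
where $B$ is the invertible matrix with columns $v_i$ and $\beta$ is bounded
and continuous. By Brouwer's theorem, $s\mapsto B^{-1}(x-\beta(s))$ has a
fixed point, so that $x=\sum_i\gamma_i(s_i)$ for some $s$. Each
$\gamma_i(s_i)$ is within $\ell^1$-distance one of $\Gamma+\Z v_i$. This
proves~\eqref{eq-cover}.

It follows that $\Gamma^{(d)}+\{r\in\Z^d:|r|_1\leq d\}$ meets every coset of
the lattice generated by the $v_i$. There are $|\det B|$ such cosets.
\end{proof1}

A {\it frame} of a box $Q$ is a connected set $\Gamma$ with
$0\in\Gamma\subset Q$ which is invariant under the coordinate reflections
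and contains, for each $i$, a point with $x_i=L_i$.

\begin{lemma}
\label{lem-frame}
There are an integer $C_0\geq 1$ and a constant $0<c_0\leq 1$ such that for
every frame $\Gamma$ of a box $Q$,
\begin{enumerate}
\item[(i)] $Q\subset\Gamma^{(C_0)}$,
\item[(ii)] $|A+\Gamma|\geq c_0|A|^{1-1/d}|Q|^{1/d}$ for all finite nonempty
  $A\subset\Z^d$.
\end{enumerate}
\end{lemma}
\begin{proof1}
  By~\eqref{eq-pluennecke}, it suffices to prove (i) and
  $|\Gamma^{(d)}|\geq c|Q|$. For these two claims we may discard the
  coordinates with $L_i=0$, since $\Gamma^{(k)}$ increases with $k$. The
  case $Q=\{0\}$ is trivial. So assume that all $L_i\geq 1$.

  Averaging over reflections shows that the convex hull of $\Gamma$ contains
  the vectors $L_ie_i$. The determinant is multilinear, so there are
  $v_1,\dots,v_d\in\Gamma$ with
$$|\det(v_1,\dots,v_d)|\geq L_1\cdots L_d\geq 3^{-d}|Q|.$$
Lemma~\ref{lem-cover} gives $|\Gamma^{(d)}|\geq c|Q|$.

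Now write $x\in Q$ in the form~\eqref{eq-cover}. Then $\sum_im_iv_i\in
(2d+1)Q$, and Cramer's rule gives $|m_i|\leq d!\,(2d+1)$. We have
$-\Gamma=\Gamma$. Since $\Gamma$ contains an edge in each coordinate
direction, all unit vectors lie in $\Gamma-\Gamma=\Gamma^{(2)}$. Hence $x$
is a sum of a bounded number of elements of $\Gamma$.
\end{proof1}

\subsection{Frames built from the walk}
Set $C_1=4d^22^d$.

\begin{lemma}
\label{lem-random}
Assume $\cone$, and let $Q$ be crossed.
\begin{enumerate}
\item[(i)] For all finite nonempty $A$, we have $\Erw_0|A-\cR_Q|\geq
  c|A|^{1-1/d}|Q|^{1/d}$.
\item[(ii)] Let $D$ be finite. For each $y\in D$, let $G_y\subset\Z^d$
  satisfy $\Prw_0(y+\cR_Q\not\subset G_y)\leq\e$. Then there is a frame
  $\Gamma$ of $Q$ such that $y+\Gamma\subset G_y$ for all but at most
  $C_1\e|D|$ points $y\in D$.
\end{enumerate}
\end{lemma}
\begin{proof1}
  For each $i$, sample $\cR_Q$ under $\Prw_0$ conditioned to contain a point
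  with $|x_i|=L_i$. Let $\Gamma$ be the union of these $d$ sets and of their
  images under the $2^d$ sign changes of the coordinates. This is a random
  frame. By $\cone$, it is a union of $d2^d$ random sets, each of which has
  a law bounded by $4d$ times the law of $\cR_Q$.

  Consequently, the mean of $|A+\Gamma|$ is at most $C_1\Erw_0|A+\cR_Q|$. As
  $-\cR_Q$ has the law of $\cR_Q$, part (i) follows from
  Lemma~\ref{lem-frame}~(ii). In the same way, the mean number of $y\in D$
  with $y+\Gamma\not\subset G_y$ is at most $C_1\e|D|$. Some realization of
  $\Gamma$ is therefore as required in (ii).
\end{proof1}

\section{Anti-concentration}
\label{Santi}
If $u$ is large on a set $A$, then by Proposition~\ref{prop-glue} it is
fairly large at all points from which $A$ can be hit. Summing over these
points gives the following bound.

\begin{lemma}
\label{lem-mass}
Let $\mu$ be arbitrary, and let $u$ be annealed harmonic in $U$. Let $A$ and
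$V$ be finite with $0\in V$ and $A-V+V\subset U$. If $u\geq s$ on $A$, then
$$s\,\Erw_0|A-\cR_V|\leq C\log^3(2|V|)\sum_{y\in U}u(y).$$
\end{lemma}
\begin{proof1}
  Let $p(y)=\Prw_0((y+\cR_V)\cap A\neq\emptyset)$. Then
$$\sum_yp(y)=\Erw_0|A-\cR_V|\geq|A|.$$
The function $p$ vanishes outside $A-V$, a subset of $U$ with at most
$|A||V|$ points. So the points with $p(y)\geq 1/(2|V|)$ contribute at least
half of the sum. At such a point we have $y+V\subset U$, and
Proposition~\ref{prop-glue}, applied to the set $A\cap(y+V)$, gives
$$u(y)\geq\frac{c\,p(y)\,s}{\log^3(4|V|^2)}.$$
Summing over these $y$ proves the claim.
\end{proof1}

\begin{proposition}
\label{prop-anti}
Assume $\cone$, and let $Q$ be crossed. If $u$ is annealed harmonic in $U$
and $A$ is finite with $A+2Q\subset U$, then
$$
\sum_{y\in A}u(y)\leq C\lambda^3\left(\frac{|A|}{|Q|}\right)^{1/d}
\sum_{y\in U}u(y).
$$
\end{proposition}
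\begin{proof1}
  Let $s_1\geq s_2\geq\dots$ be the values of $u$ on $A$. Apply
  Lemma~\ref{lem-mass} with $V=Q$ to $k$ points of $A$ which carry the
  values $s_1,\dots,s_k$. With Lemma~\ref{lem-random}~(i), this gives
$$s_k\,k^{1-1/d}\,|Q|^{1/d}\leq C\lambda^3\sum_{y\in U}u(y).$$
Now use $\sum_{k\leq|A|}k^{1/d-1}\leq d\,|A|^{1/d}$.
\end{proof1}

\begin{proof2}{Theorem~\ref{thm-general}}
  The function $u(y)=\Prw_y(X_N=0)=q_t(-y)$ is annealed harmonic in $\Z^d$
  and has total mass one. Let $n=\lceil t^2\rceil$ and $V=\Lambda_n$. Take
  $d$ independent annealed walks from the origin, with times $N_i$,
  endpoints $Y_i$ and ranges $\cR^i_V$. Let $\Gamma$ be the union of the
  sets $-\cR_V^i$, and let $\Delta=|\det(Y_1,\dots,Y_d)|^{1/d}$.

  If all $N_i\leq n$, then all $-Y_i$ lie in $\Gamma$, and
  $|\Gamma^{(d)}|^{1/d}\geq c\Delta$ by Lemma~\ref{lem-cover}. By Hadamard's
  inequality $\Delta\leq\max_iN_i$. So the event that some $N_i$ exceeds $n$
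  contributes at most $d\,\Erw[N;N>n]\leq C$ to $\Erw[\Delta]$. Since
  $|\Gamma^{(d)}|\geq 1$ always, we conclude that
  $\Erw[|\Gamma^{(d)}|^{1/d}]\geq c\,\Erw[\Delta]$.
  By~\eqref{eq-pluennecke}, every set $A'$ with $k\geq 1$ points satisfies
$$d\,\Erw_0|A'-\cR_V|\geq\Erw|A'+\Gamma|\geq c\,k^{1-1/d}\,\Erw[\Delta].$$
By Lemma~\ref{lem-mass}, the $k$th largest value $s_k$ of $q_t$ satisfies
$s_kk^{1-1/d}\,\Erw[\Delta]\leq C(\log t)^3$. It remains to sum over
$k\leq|A|$.
\end{proof2}

\section{The Harnack inequality}
\label{Sharnack}
In this section we assume $\cone$. We fix $t\in(1,\infty]$ and an admissible
box $Q$, and $\lambda$ always means $\lambda(Q)$. Put $\e_0=1/(2C_1)$, and
note that $\e_0\leq 1/(16d)$.

\subsection{The walk escapes from sparse sets}
For a box $B$ and a set $S\subset\Z^d$, let
$$p_B(y,S)=\Prw_0\left(y+\cR_B\not\subset S\right).$$
This is the probability that the walk from $y$ visits $S^c$ by time $N$ and
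before it leaves $y+B$. It equals one if $y\notin S$.

\begin{proposition}
\label{prop-escape}
If $p_Q(y,S)\leq\e_0$ for some $y$, then $|S|\geq\lambda^{-C}|Q|$.
\end{proposition}
\begin{proof1}
  We first choose parameters. By Proposition~\ref{prop-glue}, there is
  $c_1>0$ such that in the setting of that proposition,
\begin{equation}
\label{eq-simpleglue}
|A|\leq|Q|\ \text{ and }\ p\geq\e_0/2\qquad\Longrightarrow\qquad
u(x)\geq c_1\lambda^{-3}\min_Au.
\end{equation}
Let $\theta=c_1\e_0\lambda^{-3}$, and let $K$ be the smallest multiple of
$4$ with
\begin{equation}
\label{eq-K}
\frac K4\cdot\frac{c_1\lambda^{-3}\theta}{32d}>1.
\end{equation}
Define $\delta$ by $\delta^{1/d}=(c_0/2)(4K)^{-d}$. Then $K\leq C\lambda^6$
and $\delta\geq\lambda^{-C}$.

Let $Q^0\subset\dots\subset Q^n=Q$ be as in the definition of admissibility,
with half-sides $L_i^k$. We prove by induction on $k$ that for all $S$ and
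all $y$,
\begin{equation}
\label{eq-induction}
p_{Q^k}(y,S)\leq\e_0\qquad\Longrightarrow\qquad|S|\geq\delta|Q^k|.
\end{equation}
Assume the left side. By translation we may take $y=0$. If all $L_i^k<K$,
then $\delta|Q^k|\leq\delta(2K)^d\leq 1\leq|S|$, and we are done.

Otherwise, let $j$ be the largest index such that $L_i^k\geq K(L_i^j+1)$ for
some $i$, and fix such an $i$. The index $0$ qualifies and no index $\geq k$
does, so $0\leq j<k$. Write $B=Q^j$ and $\ell=L_i^j$. By maximality,
$L_{i'}^k<K(L_{i'}^j+2)$ for all $i'$. Hence
\begin{equation}
\label{eq-volumes}
|Q^k|\leq(4K)^d|B|.
\end{equation}

{\it Step 1: There is a point $z$ with $p_{2B}(z,S)\leq\theta$.} Suppose
that there is none. We show that the walk would then have too many
opportunities to leave $S$. Let $a_m=m(4\ell+1)$ for $0\leq m\leq K/4$. All
these levels are at most $L_i^k$. Let $\sigma_m$ be the hitting time of the
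hyperplane $\{x_i=a_m\}$. For $m<K/4$, define
$$
A_m=Q^k\cap\{x_i=a_m+2\ell\},\qquad U_m=S\cap\{x_i<a_{m+1}\},
$$
and let $\varphi_m$ be the indicator of $S^c\cap\{x_i<a_{m+1}\}$.

Let $E_m$ be the event that $\sigma_m$ is finite and $\sigma_m\leq
N\wedge\tau_S$. On $E_m$, condition on the path up to time $\sigma_m$. By
Remark~\ref{rem-posterior}, the environment then has a product law, and the
sites with $x_i\geq a_m$ still have law $\mu$. Let $u_m$ be the
function~\eqref{eq-harmonic} for this product law, for $U_m$ and for
$\varphi_m$. If $z\in A_m$, then $z+2B$ lies in the slab $\{a_m\leq
x_i<a_{m+1}\}$. Therefore
$$u_m(z)\geq p_{2B}(z,S)>\theta\qquad\text{for all }z\in A_m.$$
Let $\pi_m$ be the conditional probability that from time $\sigma_m$ on, the
walk hits $A_m$ by time $N$ and no later than its exit from $U_m$.

Since $Q^k$ is crossed and $\cone$ holds, the event
$$G=\left\{\cR_{Q^k}\subset S,\ \cR_{Q^k}\text{ contains a point with
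  }x_i=L_i^k\right\}$$
has probability at least $1/(8d)-\e_0\geq 1/(16d)$. On $G$, both $E_m$ and
the event defining $\pi_m$ occur. So $\Erw_0[\pi_m;E_m]\geq 1/(16d)$, which
implies
$$\Prw_0\left(E_m,\ \pi_m\geq 1/(32d)\right)\geq 1/(32d).$$
On the last event,~\eqref{eq-simpleglue} gives $u_m(X_{\sigma_m})\geq
c_1\lambda^{-3}\theta$. On $E_m$, the value $u_m(X_{\sigma_m})$ is a lower
bound for the conditional probability that $\sigma_m\leq\tau_S<\sigma_{m+1}$.
Thus
$$
\Prw_0\left(\sigma_m\leq\tau_S<\sigma_{m+1}\right)\geq
\frac{c_1\lambda^{-3}\theta}{32d},\qquad 0\leq m<K/4.
$$
These events are disjoint, and we have contradicted~\eqref{eq-K}.

{\it Step 2: Passing to the smaller scale.} Take $z$ from Step 1 and put
$$S'=\{x\in\Z^d:\ p_B(x,S)\leq\e_0\}\subset S.$$
We claim that $p_B(z,S')\leq\e_0$. Let $u$ be given by~\eqref{eq-harmonic}
with $U=S\cap(z+2B)$ and with $\varphi$ the indicator of $(z+2B)\setminus
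S$. Then $u(z)=p_{2B}(z,S)$. On the set $A=(z+B)\setminus S'$ we have
$u(x)\geq p_B(x,S)>\e_0$. A walk from $z$ which stays in $z+B$ and has not
yet hit $A$ is still in $U$. So it hits $A$ by time $\zeta$ with probability
at least $p_B(z,S')$. If this were larger than $\e_0$,
then~\eqref{eq-simpleglue} would give $u(z)>c_1\lambda^{-3}\e_0=\theta$,
against the choice of $z$. This proves the claim.

{\it Step 3: Expansion.} By the claim and the induction hypothesis for
$B=Q^j$, there is a finite $D\subset S'$ with $|D|\geq\delta|B|$. Apply
Lemma~\ref{lem-random}~(ii) to the box $B$, with $G_y=S$ and $\e=\e_0$. It
gives a frame $\Gamma$ of $B$ and a set $D'\subset D$ with $|D'|\geq|D|/2$
and $D'+\Gamma\subset S$. By Lemma~\ref{lem-frame}~(ii)
and~\eqref{eq-volumes},
$$
|S|\geq\frac{c_0}{2}\,\delta^{1-1/d}|B|\geq
\frac{c_0}{2}\,(4K)^{-d}\,\delta^{1-1/d}|Q^k|=\delta|Q^k|.
$$
This is~\eqref{eq-induction}.
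\end{proof1}

\subsection{Proof of Theorem~\ref{thm-harnack}}
Let $C_\ast=3C_0+3$ and $D=(3C_0+2)Q$. For $0<\e\leq 1/2$, put
$$M_\e=C_2\,\e^{-1}\log^3(2|Q|/\e)\leq(\lambda/\e)^C,$$
where $1/C_2$ is the constant of Proposition~\ref{prop-glue}. We first note
that
\begin{equation}
\label{eq-noincrease}
\Prw_0\Big(\max_{y+\cR_Q}u>M_\e\,u(y)\Big)\leq\e\qquad\text{for all }y\in D.
\end{equation}
Indeed, $y+Q\subset C_\ast Q$. If~\eqref{eq-noincrease} failed, the walk
from $y$ would hit $A=\{z\in y+Q:u(z)>M_\e u(y)\}$ by time $\zeta$ with
probability larger than $\e$. Proposition~\ref{prop-glue} would then give
$u(y)\geq M_\e^{-1}\min_Au>u(y)$.

Fix $x\in Q$, and consider the sets
$$
S=\{y\in x+Q:\ u(y)\leq M_{\e_0}u(x)\},\qquad H=\{y\in Q:\ u(y)\geq s\}.
$$
By assumption, $|H|\geq\rho|Q|$. By~\eqref{eq-noincrease}, we have
$p_Q(x,S)\leq\e_0$. Proposition~\ref{prop-escape} therefore gives
$|S|\geq\delta|Q|$ with $\delta=\lambda^{-C}$. Our aim is to join a point of
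$S$ to a point of $H$ in a bounded number of steps, along each of which $u$
increases by a controlled factor.

We have $S\subset 2Q$ and $H-S\subset 3Q$. So there is $v\in 3Q$ such that
the set $S_v=\{y\in S:y+v\in H\}$ satisfies
$$|S_v|\geq\frac{|S||H|}{|3Q|}\geq 3^{-d}\delta\rho|Q|.$$
Let $\e=c\,\delta\rho$, where $c$ is so small that
$3C_0C_1\e|D|<3^{-d}\delta\rho|Q|$. By~\eqref{eq-noincrease} and
Lemma~\ref{lem-random}~(ii), there are a frame $\Gamma$ of $Q$ and a set
$F\subset D$ with $|F|\leq C_1\e|D|$ such that
\begin{equation}
\label{eq-onestep}
u(y+g)\leq M_\e\,u(y)\qquad\text{for all }y\in D\setminus F\text{ and all
}g\in\Gamma.
\end{equation}
By Lemma~\ref{lem-frame}~(i), we can write $v=g_1+\dots+g_n$ with $n=3C_0$
and all $g_j\in\Gamma$. For $y\in S_v$, the points $y+g_1+\dots+g_j$ with
$0\leq j<n$ lie in $D$. The number of $y$ for which one of them lies in $F$
is at most $n|F|<|S_v|$. Hence there is $y\in S_v$ for which none does.
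Applying~\eqref{eq-onestep} $n$ times, we obtain
$$
s\leq u(y+v)\leq M_\e^n\,u(y)\leq M_\e^nM_{\e_0}\,u(x)\leq
(\lambda/\rho)^C\,u(x).
$$
As $x\in Q$ was arbitrary, the theorem is proved.\hfill$\Box$

\section{Local estimates}
\label{Slocal}
\subsection{The annealed heat kernel}
\begin{proof2}{Theorem~\ref{thm-local}}
  By $\cone$ and translation invariance, $q_t(x)=\Prw_x(X_N=0)$. So $q_t$ is
  annealed harmonic in $\Z^d$, with total mass one. Part (ii) is now
  Proposition~\ref{prop-anti}.

  For (i), let $H=\{x\in Q:q_t(x)\geq 1/(4|Q|)\}$. Since $Q$ is natural,
  $\Prw_0(X_N\in Q)\geq 3/4$, and hence $\Prw_0(X_N\in H)\geq 1/2$. By (ii),
\begin{equation}
\label{eq-H}
|H|\geq c\lambda^{-3d}|Q|.
\end{equation}
Theorem~\ref{thm-harnack} with $s=1/(4|Q|)$ proves (i).

For (iii), let $K=\lceil\lambda^a\rceil$, with $a\geq 1$ to be chosen. Let
$V$ be the box with half-sides $K(2L_i+1)$, so that $|V|\leq(3K)^d|Q|$. If
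$\tau_V\leq N$, then for some $i$ the set $\cR_V$ contains $K$ points whose
$i$th coordinates differ pairwise by at least $2L_i+1$. In that case
$|H-\cR_V|\geq K|H|$. Lemma~\ref{lem-mass} and~\eqref{eq-H} give
$$
\Prw_0(\tau_V\leq N)\leq\frac{C\,|Q|\log^3(2|V|)}{K|H|}\leq
Ca^3\lambda^{3d+3-a}\leq\frac{1}{3\lambda}
$$
for $a=a(d)$ large. Now let $b>0$. The points of $V$ with
$q_t<\lambda^{-b}/|Q|$ have total mass at most $(3K)^d\lambda^{-b}$. There
are at most $\lambda^{-b}|Q|$ points with $q_t>\lambda^b/|Q|$, and by (ii)
their mass is at most $C\lambda^{3-b/d}$. Both masses are below
$1/(3\lambda)$ for $b=b(d)$ large. This proves (iii).
\end{proof2}

\subsection{Exit laws}
We now assume $\ciso$ and take $t=\infty$. By Lemma~\ref{lem-boxes},
Theorem~\ref{thm-harnack} applies to all cubes, and by translation
invariance to their translates. Two translates of $\Lambda_\ell$ whose
centers are at $\ell^\infty$-distance at most $\ell$ share at least a
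fraction $2^{-d}$ of their points. Applying the theorem once per cube, we
get the following chained version.

\begin{lemma}
\label{lem-chain}
Let $\ell\geq 1$, and let $x_0,\dots,x_n\in\Z^d$ satisfy
$|x_{j+1}-x_j|_\infty\leq\ell$. Let $u$ be annealed harmonic in a set
containing all the cubes $x_j+\Lambda_{C_\ast\ell}$. If $u\geq s$ on a
fraction $\rho$ of $x_0+\Lambda_\ell$, then
$$u(x_n)\geq s\,\rho^C\,(2+\log\ell)^{-C(n+1)}.$$
\end{lemma}

We also use that by symmetry, the annealed walk started at the center of a
cube leaves it through any given face with probability $1/(2d)$.

\vskip2ex
\begin{proof2}{Theorem~\ref{thm-exit}}
  (i) In this part, constants may depend on $\alpha$. The function
  $u(y)=\Prw_y(X_{\tau_{\Lambda_L}}=z)$ is annealed harmonic in $\Lambda_L$.
  For $y\in\Lambda_L$, it is at most the probability that the walk from $y$
  first meets $\{x_1=L+1\}$ at $z$. By translation invariance, these
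  probabilities sum to at most one when $y$ runs over a hyperplane
  $\{y_1=\text{const}\}$. Hence
\begin{equation}
\label{eq-totalmass}
\sum_{y\in\Lambda_L}u(y)\leq 2L+1.
\end{equation}

Next we show that a fixed fraction of this bound is attained away from the
boundary. Let $r=\lfloor\alpha L/4\rfloor$ and
$$
W=\left\{y\in\Z^d:\ L-2r\leq y_1\leq L-r,\ |y_i-z_i|\leq 2r\text{ for }i\geq
  2\right\}\subset\Lambda_{L-r}.
$$
Let $r\leq j\leq 2r$, and let $w$ be a point through which the walk can
leave $\Lambda_j$ with $w_1=j+1$. Then $y=z-w$ lies in $W$, has $y_1=L-j$
and satisfies $y+\Lambda_j\subset\Lambda_L$. Therefore
$$u(z-w)\geq\Prw_0\big(X_{\tau_{\Lambda_j}}=w\big).$$
Summing over $w$ and $j$ gives $\sum_{y\in W}u(y)\geq r/(2d)$.

Put $s=r/(4d|W|)\geq cL^{1-d}$ and $H=\{y\in W:u(y)\geq s\}$. Then
$\sum_{y\in H}u(y)\geq r/(4d)$. Let $\ell=\lfloor r/C_\ast\rfloor$.
Proposition~\ref{prop-anti} with $Q=\Lambda_\ell$, together
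with~\eqref{eq-totalmass}, yields
$$|H|\geq c(\log L)^{-3d}|\Lambda_\ell|.$$
The set $W$ is covered by a bounded number of translates of $\Lambda_\ell$
with centers in $W$. So for some $x_0\in W$, we have $u\geq s$ on a fraction
$c(\log L)^{-3d}$ of $x_0+\Lambda_\ell$. Both $x_0$ and $x$ lie in
$\Lambda_{L-r}$. They can be joined inside this cube by at most $C$ steps of
$\ell^\infty$-length at most $\ell$. Since $C_\ast\ell\leq r$,
Lemma~\ref{lem-chain} applies and gives $u(x)\geq L^{1-d}(\log L)^{-C}$.

(ii) Let $u(y)$ be the annealed probability that the walk from $y$ leaves
$[-L,kL]\times[-L,L]^{d-1}$ through the face $\{x_1=kL+1\}$. If $0\leq
kL-y_1\leq L/2$ and $|y_i|\leq L/2$ for $i\geq 2$, then the cube
$y+\Lambda_{kL-y_1}$ lies in this set, and so $u(y)\geq 1/(2d)$. In
particular, this bound holds on all of $x_0+\Lambda_\ell$, where
$$x_0=(kL-\lfloor L/4\rfloor)e_1,\qquad\ell=\lfloor L/(4C_\ast)\rfloor.$$
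Join $x_0$ to the origin along the first axis in at most $Ck$ steps of
length at most $\ell$. Lemma~\ref{lem-chain} gives $u(0)\geq(\log L)^{-Ck}$.
\end{proof2}

\end{document}
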